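\documentclass[11pt]{article}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Do}{\mathsf D_{\mathrm o}}
\newcommand{\LL}{\mathsf L}
\newcommand{\UT}{\operatorname{UT}}
\newcommand{\eps}{\varepsilon}

\title{A Disproof of Dimitrov's Conjecture\\
on the Ordered Davenport Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a finite $p$-group, $\Do(P)$ its ordered Davenport constant, and
$\LL(P)$ the Loewy length of $\Fp[P]$.  Dimitrov conjectured in 2004 that
$\Do(P)=\LL(P)$.  We show that, for every prime $p$,
\[
  \sup_P\ \LL(P)/\Do(P)=\infty .
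\]
For odd $p$ the conjecture already fails for the Heisenberg groups over
$\Z/p^k\Z$ with $k$ large, where $\Do=(3+o(1))p^k$ and $\LL=4p^k-3$.  More
generally, for fixed $p$, Olson's formula for abelian $p$-groups holds
asymptotically for groups of class less than $p$ with a bounded number of
generators.  The proof rests on a coset-filling theorem, by which a short
noncommuting stretch of a word can imitate any reordering of the remaining
terms.  This allows us to sort a typical word into nearly constant pieces and
to treat each piece by a group-algebra argument.  An ergodic theorem then
passes from typical words to all words.
\end{abstract}

\section{Introduction}

A \emph{word} over a group is a finite ordered list $S=(g_1,\ldots,g_\ell)$
of its elements.  For a set $X$ of positions, let $g_X$ be the product of the
$g_i$ with $i\in X$, taken in increasing order of $i$.  Put
\[
 \Pi(S)=\{g_X:X\ne\emptyset\},\qquad \Pi_0(S)=\Pi(S)\cup\{1\}.
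\]
The \emph{ordered Davenport constant} $\Do(P)$ of a finite group $P$, which
goes back to Olson and White \cite{OlsonWhite}, is the least $\ell$ such that
$1\in\Pi(S)$ for every word $S$ of length $\ell$ over $P$.  If $P$ is a
$p$-group, its \emph{Loewy length} $\LL(P)$ is the nilpotency index of the
augmentation ideal of $\Fp[P]$.

Olson \cite{OlsonI} showed that both numbers equal $1+\sum_j(n_j-1)$ for the
abelian $p$-group $C_{n_1}\times\cdots\times C_{n_t}$.  Dimitrov
\cite{Dimitrov}, who called $\Do$ the strong Davenport constant, proved
$\Do(P)\le\LL(P)$ for all finite $p$-groups and conjectured that equality
always holds.  He verified this for $\UT_3(\Fp)$ with $p\equiv3\pmod4$.
Godara, Joshi and Mazumdar \cite{GJM1,GJM2} confirmed the conjecture for
groups with a cyclic subgroup of index $p$ and for several families of
two-generator groups of class two.  In particular, for odd $p$ they computed
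$\LL(\UT_3(\Z/p^k\Z))=4p^k-3$ and showed that $\Do$ takes this value when
$k=1$.  To our knowledge, no counterexample was known.

We disprove the conjecture for every prime.  Write $P^q$ for the subgroup
generated by the $q$th powers, where $q$ is a power of $p$.  Our general
result, Theorem~\ref{thm:transfer}, is the bound
\[
  \Do(P)\le(1+\eps)\,q\,\LL(P^q)+C,
\]
where $C$ depends only on $p$, $q$, $\eps$, the class of $P$ and its number
of generators.  It shows that $\LL/\Do$ is unbounded on metabelian $p$-groups
for each fixed $p$ (Theorem~\ref{thm:main}).  It also determines $\Do$
asymptotically for the Heisenberg groups above, and for all groups of class
less than $p$ with a bounded number of generators (Theorems~\ref{thm:UT}
and~\ref{thm:regular}).

The strategy comes from Volkmann's determination of the small Davenport
constant of $\UT_3(\Fp)$ \cite{Volkmann}, a problem in which terms may be
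permuted.  There, the products of a noncommuting block spread out until they
fill a coset of the commutator subgroup, and a degree argument controls the
subsums that fall in a given subgroup.  Sections~\ref{sec:fill}
and~\ref{sec:relative} give counterparts of these two steps for products
whose order is prescribed.  Section~\ref{sec:transfer} combines them.

\section{Ordered products and relative depth}

In Sections 2, 4 and 5, $G$ is a topologically finitely generated nilpotent
pro-$p$ group.  It is compact and metrizable.  For a closed subgroup $H$, we
write $H'$ for its closed commutator subgroup.  We use three standard facts
\cite[Chapters 1 and 3]{DDMS}.
\begin{itemize}
\item[(G1)] There is $d\ge1$ such that every closed subgroup of $G$ is
topologically generated by $d$ elements.
\item[(G2)] For every power $b$ of $p$, some open normal subgroup of $G$
consists of $b$th powers of elements of $G$.  In particular, $G^b$ is open.
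\item[(G3)] A subset of a closed subgroup $H$ that topologically generates
$H/H'$ also topologically generates $H$.
\end{itemize}
Fact (G1) holds because $G$ has a finite series with procyclic factors.  It
implies that $G$ has a powerful open subgroup.  The $b$th powers in that
subgroup form an open subgroup, which gives (G2).

Fix a power $q$ of $p$.  Let $U=G^q$, and let $J$ be the augmentation ideal
of the ordinary (uncompleted) group algebra $\Fp[U]$.  The \emph{depth}
$\delta(S)$ of a word $S$ over $G$ is the largest integer $D$ with
$0\le D\le|S|/q$ such that
\[
  1-f\in J^D
  \quad\text{for some $f$ in the $\Fp$-span of }\Pi(S)\cap U .
\]
The value $D=0$ always qualifies, with $f=0$.

\begin{lemma}[Congruences]\label{lem:cong}
Let $n\ge q$ be a power of $p$.  If $u\in U$ and $u'\in uG^n$, then $u'\in U$
and $u-u'\in J^{n/q}$.
\end{lemma}

\begin{proof}
The elements $x\in U$ with $x-1\in J^{n/q}$ form a subgroup.  It contains
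$G^n$, because $g^n-1=(g^q-1)^{n/q}$ for all $g\in G$.
\end{proof}

\begin{lemma}[Properties of depth]\label{lem:depth}
Let $S,T$ be words over $G$.
\begin{enumerate}
\item[(a)] Their concatenation satisfies $\delta(ST)\ge\delta(S)+\delta(T)$.
\item[(b)] On words of a fixed length, $\delta$ is locally constant.
\item[(c)] If $\pi$ is a homomorphism from $G$ onto a finite $p$-group $P$
and $\delta(S)\ge\LL(P^q)$, then $1\in\Pi(\pi(S))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use $(1-f)(1-f')=1-(f+f'-ff')$ and $\Pi(S)\Pi(T)\subseteq\Pi(ST)$.
For (b), take a power $n\ge\max(q,|S|)$ of $p$.  By Lemma~\ref{lem:cong},
$\delta(S)$ depends only on the terms of $S$ modulo $G^n$.  In (c), the
induced map $\Fp[U]\to\Fp[P^q]$ kills $J^{\delta(S)}$.  So a linear
combination of elements of $\Pi(\pi(S))$ equals $1$, and one of these
elements must be the identity.
\end{proof}

Our aim is to show that every long word has depth $(1-o(1))|S|/q$.

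\section{The coset-filling theorem}\label{sec:fill}

In this section, $H$ is a finite nilpotent group of class at most $c$ whose
exponent divides $n\ge2$, and $\gamma_j=\gamma_j(H)$ is its lower central
series.  The first lemma is the familiar distortion of the commutator
subgroup of a nilpotent group.

\begin{lemma}[Short commutators]\label{lem:short}
There is $\lambda=\lambda(c,r)\ge1$ such that, if $h_1,\ldots,h_r$ generate
$H$, then every element of $H'$ is a product of at most $\lambda\sqrt n$
factors $h_i^{\pm1}$.  Moreover, $|H|\le n^{r+r^2+\cdots+r^c}$.
\end{lemma}

\begin{proof}
The abelian group $\gamma_j/\gamma_{j+1}$ is generated by the $r^j$
left-normed commutators $z=[h_{i_1},\ldots,h_{i_j}]$.  This gives the bound
on $|H|$.

Let $j\ge2$ and $m=\lceil\sqrt n\,\rceil$.  An exponent $0\le t<n$ can be
written as $t=am+a'$ with $0\le a,a'<m$.  Commutators of weight $j$ are
multilinear modulo $\gamma_{j+1}$, so
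\[
 z^t\equiv[h_{i_1}^{\,a},h_{i_2}^{\,m},h_{i_3},\ldots,h_{i_j}]\,z^{a'}
 \pmod{\gamma_{j+1}}.
\]
Thus each class in $\gamma_j/\gamma_{j+1}$ contains a product of
$O_{c,r}(\sqrt n)$ factors $h_i^{\pm1}$.  Given an element of $H'$, divide it
by such products for $j=2,\ldots,c$ in turn.
\end{proof}

The next result takes the place of the order-value growth theorem of
\cite{Volkmann}.  Its proof uses the translation function of Erd\H{o}s and
Heilbronn \cite{EH}, which Olson \cite{OlsonSets} applied to nonabelian
groups.

\begin{theorem}[Coset filling]\label{thm:fill}
There is $\kappa=\kappa(c,r)$ with the following property.  Let $S$ be a
concatenation of at least $\kappa\sqrt n\log n$ words over $H$, each of which
has among its terms a generating set of $H$ with at most $r$ elements.  Then
$\Pi_0(S)$ contains a coset of $H'$.
\end{theorem}

\begin{proof}
Call a subset of $H$ \emph{heavy} if it contains more than half of some coset
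of $H'$.  Write $S=S_1S_2\cdots$, and put $X_i=\Pi_0(S_1\cdots S_i)$, so that
$\{1\}=X_0\subseteq X_1\subseteq\cdots$.  Suppose that $X=X_i$ is not heavy.
Then
\[
 \sum_{z\in H'}|X\cap Xz|=\sum_{Q\in H/H'}|X\cap Q|^2\le\tfrac12|X|\,|H'|.
\]
Hence the function $\beta(z)=|Xz\setminus X|$ is at least $|X|/2$ at some
$z\in H'$.  It satisfies $\beta(z^{-1})=\beta(z)$ and
$\beta(zz')\le\beta(z)+\beta(z')$ on $H$.  By Lemma~\ref{lem:short}, some
term $h$ of $S_{i+1}$ has $\beta(h)\ge|X|/(2\lambda\sqrt n)$.  Since
$X_{i+1}\supseteq X\cup Xh$,
\[
 |X_{i+1}|\ge\Big(1+\frac1{2\lambda\sqrt n}\Big)|X_i|.
\]
As $\log|H|=O_{c,r}(\log n)$, the set $X_t$ is heavy for some
$t=O_{c,r}(\sqrt n\log n)$.

For $\kappa$ large enough we can therefore write $S=S'S''$ with both
$\Pi_0(S')$ and $\Pi_0(S'')$ heavy.  Choose $Y\subseteq\Pi_0(S')\cap yH'$ and
$Z\subseteq\Pi_0(S'')\cap zH'$, each with more than $|H'|/2$ elements.  For
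every $w\in yzH'$, the subsets $Y^{-1}w$ and $Z$ of $zH'$ intersect.  Thus
$yzH'\subseteq YZ\subseteq\Pi_0(S)$.
\end{proof}

\section{A relative subproduct theorem}\label{sec:relative}

Fix a power $b$ of $p$ with $b\ge q$ and $b>2dp$.  By (G2), choose an open
normal subgroup $V$ of $G$ consisting of $b$th powers.

For a nonempty set $B\subseteq G$, let $H_B$ be the closed subgroup it
generates.  We regard $H_B/H_B'$ as an additive $\Z_p$-module and write
$\bar g$ for the image of $g\in H_B$.  Let $K_B$ be the submodule generated by
the differences $\bar g-\bar h$ with $g,h\in B$.  By (G1), it can be
generated by $d$ elements.

A \emph{cluster} is a subset $B$ of a single coset of $V$, together with a
partition into nonempty \emph{cells} $B^0,\ldots,B^e$, where $0\le e\le d$,
satisfying the following condition.  There are $y\in B^0$ and generators
$\xi_1,\ldots,\xi_e$ of $K_B$ such that, with $\xi_0=0$,
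\[
  \bar g\in\bar y+\xi_j+pK_B\qquad(g\in B^j,\ 0\le j\le e).
\]
A single point is a cluster with $e=0$.

\begin{lemma}[Transversals]\label{lem:transversal}
If $B$ is a cluster and $h_j\in B^j$ for $0\le j\le e$, then
$h_0,\ldots,h_e$ topologically generate $H_B$.
\end{lemma}

\begin{proof}
The differences $\bar h_j-\bar h_0\in\xi_j+pK_B$ generate $K_B$ by Nakayama's
lemma.  Together with $\bar h_0$ they generate $H_B/H_B'$.  Apply (G3).
\end{proof}

The covering lemma below is a standard use of Olson's group-algebra method;
compare \cite{Peng}.

\begin{lemma}[Covering by switches]\label{lem:switch}
Let $K$ be a $\Z_p$-module generated by $\xi_1,\ldots,\xi_e$, and let $m$ be a
power of $p$.  Suppose that a list consists of $m-1$ elements of $\xi_j+pK$
for each $1\le j\le e$.  Then its subsums, including the empty one, represent
every class of $K/mK$.
\end{lemma}

\begin{proof}
We may assume that $m>1$ and $e\ge1$.  Map $(\Z/m\Z)^e$ onto $K/mK$ by sending
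the $j$th basis vector to $\xi_j$.  Lift the $m-1$ elements of $\xi_j+pK$ to
vectors congruent to the $j$th basis vector modulo $p$.  The group algebra of
$(\Z/m\Z)^e$ is
\[
 \Fp[x_1,\ldots,x_e]/(x_1^m,\ldots,x_e^m),
\]
where $1+x_j$ corresponds to the $j$th basis vector.  Each of these lifts
$\zeta$ then equals $1+x_j$ plus terms of degree at least two.  Monomials of
degree greater than $e(m-1)$ vanish, so the product over all lifts is
\[
 \prod_\zeta(\zeta-1)=\prod_{j=1}^e x_j^{m-1}
 =\prod_{j=1}^e\sum_{a=0}^{m-1}(1+x_j)^a .
\]
Every group element occurs on the right, whereas only subsums of the lifts
can occur on the left.
\end{proof}

In the next theorem it is essential that the factor $w$ can be prescribed at
no cost in the exponent $D$.

\begin{theorem}[Relative subproducts]\label{thm:relative}
Let $B$ be a cluster, and let $w$ be a product, possibly empty, of elements
of $B$.  Let $T$ be a word over $B$ of length $N\ge b$ with at least $dpN/b$
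terms in each cell.  Then there is $f$ in the $\Fp$-span of
$U\cap w\Pi(T)H_B'$ such that
\[
  1-f\in J^D,\qquad
  D=\Big\lfloor\Big(1-\frac{2dp}{b}\Big)\frac Nq\Big\rfloor .
\]
\end{theorem}

\begin{proof}
We may assume that $D\ge1$.  Put $K=K_B$, let $t_0$ be the number of factors
of $w$, and let $m$ be the power of $p$ with $N/b\le m<pN/b$.  For each
$1\le j\le e$, form $m-1$ pairs consisting of a term of $T$ in $B^0$ and a
term of $T$ in $B^j$.  There are $t=e(m-1)<dpN/b$ pairs, so they can be chosen
disjoint.

Let $1\le i\le N-2t$.  Select any $i$ unpaired terms, together with the member
in $B^0$ of every pair.  With $\bar w$, their images sum to an element of
$(t_0+t+i)\bar y+K$.  Switching a pair to its member in $B^j$ changes this sum
by an element of $\xi_j+pK$.  By Lemma~\ref{lem:switch}, suitable switches
give a nonempty set $Y$ of positions of $T$ with
\[
  \bar w+\bar g_Y\in(t_0+t+i)\bar y+mK.
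\]
The image of $H_B\cap V$ in $H_B/H_B'$ is a closed subgroup containing all
differences of elements of $B$, so it contains $K$.  Hence the coset
$wg_YH_B'$ contains an element $y^{t_0+t+i}v^m$ with $v\in V$.  By the choice
of $V$, we have $v^m\in G^{bm}$.

The exponents $t_0+t+i$ run through $N-2t\ge qD$ consecutive integers.  They
therefore include $qa,q(a+1),\ldots,q(a+D-1)$ for some $a\ge1$.  Put $x=y^q$.
Since $bm/q\ge N/q\ge D$, Lemma~\ref{lem:cong} provides elements
\[
 u_j\in U\cap w\Pi(T)H_B',\qquad u_j\equiv x^{a+j}\pmod{J^D}
 \qquad(0\le j<D).
\]
In $\Fp[X]/(X-1)^D$ the element $X$ is a unit, so $X^a,\ldots,X^{a+D-1}$ is a
basis.  Write $1=\sum_j\alpha_jX^{a+j}$ in this ring.  As $(x-1)^D\in J^D$,
the element $f=\sum_j\alpha_ju_j$ has the required property.
\end{proof}

\section{A uniform transfer theorem}\label{sec:transfer}

\begin{lemma}[Balanced clusters]\label{lem:clusters}
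Let $b$ and $V$ be as in Section~\ref{sec:relative}, let $\nu$ be a Borel
probability measure on $G$, and let $\eps>0$.  There are finitely many
disjoint clusters, of total measure greater than $1-\eps$, such that the
cells of each cluster are Borel sets of equal positive measure.
\end{lemma}

\begin{proof}
It suffices to find one such cluster in every Borel set $E$ of positive
measure.  A maximal disjoint family of such clusters is then countable and
has full measure, and we take a finite subfamily.

If $E$ contains a point of positive measure, take that point.  Otherwise
$\nu$ is nonatomic on $E$.  Shrink $E$ so that it lies in one coset of $V$ and
still has positive measure.  After removing a null set, we may also assume
that every nonempty relatively open subset of $E$ has positive measure.

Fix $y_0\in E$.  The differences $\bar y-\bar y_0$ with $y\in E$ generate
$K_E$.  So there are $y_1,\ldots,y_e\in E$, with $e\le d$, such that the
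elements $\xi_j=\bar y_j-\bar y_0$ give a basis of $K_E/pK_E$.  The $\xi_j$
generate $K_E$, and by (G3) the elements $y_0,\ldots,y_e$ topologically
generate $H_E$.  Since $pK_E$ is open in $K_E$, the sets
\[
  E^j=\{g\in E:\bar g\in\bar y_j+pK_E\}\qquad(0\le j\le e)
\]
are relatively open in $E$.  They are disjoint and nonempty, and hence have
positive measure.  By nonatomicity we can choose Borel sets
$B^j\subseteq E^j$ of equal positive measure with $y_j\in B^j$.  Their union
$B$ has $H_B=H_E$ and $K_B=K_E$, so it is a cluster.
\end{proof}

The following proof sets aside short stretches that will later correct all
errors of order, in the manner of the absorbing method \cite{RRS}.

\begin{lemma}[Typical words]\label{lem:typical}
Let $\mu$ be an ergodic shift-invariant Borel probability measure on
$G^{\mathbb N}$.  For $\mu$-almost every sequence $(g_1,g_2,\ldots)$,
\[
  \lim_{\ell\to\infty}\frac{\delta(g_1,\ldots,g_\ell)}{\ell}=\frac1q .
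\]
\end{lemma}

\begin{proof}
The upper bound is part of the definition of $\delta$.  Fix $0<\eps<1$, and
choose $b$ and $V$ as in Section~\ref{sec:relative}, with
\begin{equation}\label{eq:b}
  2dp/b<\eps/(d+1).
\end{equation}
Let $\nu$ be the distribution of $g_1$, and let $B_1,\ldots,B_s$ be the
clusters from Lemma~\ref{lem:clusters}.  A position has \emph{colour} $i$ if
its term lies in $B_i$; some positions may have no colour.  For nonempty
$I\subseteq\{1,\ldots,s\}$, let $H_I$ be the closed subgroup generated by
$\bigcup_{i\in I}B_i$.

Call an interval of positions \emph{complete} if its terms meet every cell of
every cluster.  By Birkhoff's theorem, almost every sequence visits each cell
with frequency equal to the measure of that cell.  In particular, there is
$m_0$ such that $[1,m_0]$ is complete with positive probability.  By
Birkhoff's theorem again, the starting points of complete intervals of length
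$m_0$ almost surely have positive density.  Fix a sequence with both
properties.  Then its first $O(t)$ positions contain $t$ disjoint complete
intervals.  Here and below, implied constants may depend on all the data fixed
so far.

Let $\ell$ be large, put $S=(g_1,\ldots,g_\ell)$, and let $n$ be the power of
$p$ with $\ell\le n<p\ell$.

\smallskip
\emph{Step 1: the absorbing intervals.}
Let $c$ be the class of $G$.  For the nonempty sets
$I\subseteq\{1,\ldots,s\}$, choose pairwise disjoint intervals $R_I$, each
containing at least $\kappa(c,s(d+1))\sqrt n\log n$ disjoint complete
intervals.  They can all be placed in $[1,\ell_0]$, where
$\ell_0=O(\sqrt\ell\log\ell)$.

By Lemma~\ref{lem:transversal}, in each complete interval the terms with
colours in $I$ include a topological generating set of $H_I$ with at most
$s(d+1)$ elements.  Apply Theorem~\ref{thm:fill} to the image of $H_I$ in
$G/G^n$ and to the terms in $R_I$ with colours in $I$.  Let
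$F_I\subseteq R_I$ be a set of positions, all with colours in $I$, whose
product lies in the coset so obtained.  Then
\begin{equation}\label{eq:absorb}
 \text{each element of $g_{F_I}H_I'$ is congruent modulo $G^n$ to some $g_Z$
 with $Z\subseteq R_I$.}
\end{equation}
Let $F(i)$ be the set of positions of colour $i$ in $\bigcup_IF_I$, and put
$w_i=g_{F(i)}$.  Let $T_i$ be the word formed by the terms of colour $i$ among
$g_{\ell_0+1},\ldots,g_\ell$.

\smallskip
\emph{Step 2: sorting by colour.}
Let $I\ne\emptyset$, let $u_i\in w_i\Pi(T_i)H_{B_i}'$ for $i\in I$, and let
$u=\prod_{i\in I}u_i$, in increasing order of $i$.  We claim that $u$ is
congruent modulo $G^n$ to an element of $\Pi(S)$.

Write $u_i\in w_ig_{Y_i}H_{B_i}'$, where $Y_i\subseteq[\ell_0+1,\ell]$ is a
nonempty set of positions of colour $i$.  Put
\[
  X=\bigcup_{i\in I}\bigl(F(i)\cup Y_i\bigr).
\]
All terms indexed by $X$ lie in $H_I$, and $H_{B_i}'\le H_I'$ for $i\in I$.
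Hence $u\in g_XH_I'$.  The absorbing intervals are disjoint, and all colours
occurring in $F_I$ belong to $I$, so $X\cap R_I=F_I$.  Let $X^-$ and $X^+$ be
the parts of $X$ before and after $R_I$.  Then
$g_X=g_{X^-}g_{F_I}g_{X^+}$, and normality of $H_I'$ in $H_I$ gives
\[
  g_{X^-}^{-1}\,u\,g_{X^+}^{-1}\in g_{F_I}H_I' .
\]
By \eqref{eq:absorb}, there is $Z\subseteq R_I$ such that
$u\equiv g_{X^-\cup Z\cup X^+}\pmod{G^n}$.  This set of positions contains
every $Y_i$ with $i\in I$, so it is nonempty.  The claim follows.

\smallskip
\emph{Step 3: the depth.}
We have $|T_i|=(\nu(B_i)+o(1))\ell$, and each cell of $B_i$ contains a
proportion at least $1/(d+1)-o(1)$ of the terms of $T_i$.  By \eqref{eq:b},
Theorem~\ref{thm:relative} applies for large $\ell$.  It gives $f_i$ in the
span of $U\cap w_i\Pi(T_i)H_{B_i}'$ such that
\[
  1-f_i\in J^{D_i},\qquad (1-\eps)|T_i|/q-1\le D_i\le|T_i|/q .
\]
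Put $D=\sum_iD_i$, so that $D\le\ell/q\le n/q$, and define $f$ by
\[
  1-f=(1-f_1)(1-f_2)\cdots(1-f_s)\in J^D .
\]
Then $f$ is a linear combination of elements $u\in U$ of the form treated in
Step~2.  Replace each of them by an element of $\Pi(S)$ congruent to it modulo
$G^n$.  By Lemma~\ref{lem:cong}, the new elements lie in $U$, and $f$ is
unchanged modulo $J^D$.  Therefore
\[
  \delta(S)\ge D\ge(1-\eps)^2\ell/q-o(\ell).
\]
Finally, let $\eps$ tend to zero along a sequence.
\end{proof}

To reach all words we use the semi-uniform subadditive ergodic theorem
\cite{Schreiber,SturmanStark}; see also \cite[Theorem A.3]{Morris}.  Let
$\sigma$ be a continuous self-map of a compact metric space, and let
$\varphi_1,\varphi_2,\ldots$ be continuous real functions on that space with
$\varphi_{\ell+m}\le\varphi_\ell+\varphi_m\circ\sigma^\ell$.  The theorem
states that
\begin{equation}\label{eq:semi}
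 \lim_{\ell\to\infty}\frac1\ell\max\varphi_\ell
 =\sup_\mu\ \lim_{\ell\to\infty}\frac1\ell\int\varphi_\ell\,d\mu,
\end{equation}
where $\mu$ ranges over the ergodic $\sigma$-invariant Borel probability
measures.

\begin{theorem}[Transfer to a power subgroup]\label{thm:transfer}
Let $p$ be a prime, $q$ a power of $p$, $r,c\ge1$ and $\eps>0$.  There is
$C=C(p,q,r,c,\eps)$ such that every finite $r$-generator $p$-group $P$ of
class at most $c$ satisfies
\[
  \Do(P)\le(1+\eps)\,q\,\LL(P^q)+C .
\]
\end{theorem}

\begin{proof}
Let $G$ be the free nilpotent pro-$p$ group of class $c$ on $r$ generators.
By Lemma~\ref{lem:depth}(a) and (b), formula \eqref{eq:semi} applies to the
shift on $G^{\mathbb N}$ and the functions
$\varphi_\ell=-\delta(g_1,\ldots,g_\ell)$.  Its right side is $-1/q$, by
Lemma~\ref{lem:typical} and bounded convergence.  Hence there is $\ell_1$ such
that every word $S$ over $G$ of length $\ell\ge\ell_1$ has
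\[
  \delta(S)\ge\frac{\ell}{(1+\eps)q}.
\]
The group $P$ is a quotient of $G$.  Take any word over $P$ of length
$\max\bigl(\ell_1,\lceil(1+\eps)q\LL(P^q)\rceil\bigr)$ and lift it to $G$.  By
Lemma~\ref{lem:depth}(c), some nonempty ordered subproduct of the original
word is $1$.  So $C=\ell_1+1$ suffices.
\end{proof}

\section{The Heisenberg groups and other counterexamples}

For a finite $p$-group $Q$, the descending Jennings series is defined by
$M_1=Q$ and $M_w=[M_{w-1},Q]\,M_{\lceil w/p\rceil}^{\,p}$ for $w\ge2$.
Jennings' formula \cite{Jennings} reads
\begin{equation}\label{eq:jennings}
 \LL(Q)=1+(p-1)\sum_{w\ge1}w\log_p|M_w:M_{w+1}|
       =1+(p-1)\sum_{w\ge1}\log_p|M_w| .
\end{equation}
By its definition, $\LL$ does not increase on passing to a subgroup.  Call
elements $y_1,\ldots,y_t$ of orders $n_1,\ldots,n_t$ \emph{independent} if the
products $y_1^{a_1}\cdots y_t^{a_t}$ with $0\le a_j<n_j$ are distinct.

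\begin{lemma}[Loewy estimates]\label{lem:loewy}
Let $Q$ be a finite $p$-group.
\begin{enumerate}
\item[(a)] If $y_1,\ldots,y_t$ are independent, and $y_j\in\gamma_{w_j}(Q)$
has order $n_j$, then
\[
 \Do(Q)\ge1+\sum_j(n_j-1),\qquad \LL(Q)\ge1+\sum_jw_j(n_j-1).
\]
\item[(b)] If $Q=Q_0\ge Q_1\ge\cdots$ is a chain of subgroups ending in $1$
with $[Q_i,Q]Q_i^{\,p}\le Q_{i+1}$, then
\[
 \LL(Q)\le1+(p-1)\sum_{i\ge0}p^i\log_p|Q_i:Q_{i+1}| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The word consisting of $n_1-1$ copies of $y_1$, then $n_2-1$ copies of
$y_2$, and so on, has no nonempty ordered subproduct equal to $1$.  For the
second bound, note that $y_j^{p^i}\in M_{w_jp^i}$.  By independence,
$\log_p|M_w|$ is at least the number of pairs $(j,i)$ with $1\le p^i<n_j$ and
$w_jp^i\ge w$.  Sum over $w$ and use \eqref{eq:jennings}.

(b) For $w\ge2$, both $w-1$ and $\lceil w/p\rceil$ are at least $w/p$.
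Induction on $w$ therefore gives $M_w\le Q_{\lceil\log_pw\rceil}$.  Exactly
$p^i$ values of $w$ satisfy $\lceil\log_pw\rceil\le i$, so
\eqref{eq:jennings} gives the bound.
\end{proof}

\begin{theorem}[Unitriangular groups]\label{thm:UT}
Fix an integer $m\ge3$ and a prime $p\ge m$, and let $P=\UT_m(\Z/p^k\Z)$.  As
$k\to\infty$,
\[
 \Do(P)=\Big(\binom m2+o(1)\Big)p^k,
 \qquad\text{whereas}\qquad
 \LL(P)\ge1+\binom{m+1}3(p^k-1).
\]
In particular, for each odd prime $p$ and all large $k$, the Heisenberg group
$\UT_3(\Z/p^k\Z)$ is a counterexample to Dimitrov's conjecture.
\end{theorem}

\begin{proof}
The elementary matrix $1+E_{ij}$, $i<j$, has order $p^k$ and lies in
$\gamma_{j-i}(P)$.  Listed by increasing $j-i$, these matrices are
independent, since the exponents in a product can be read off one
superdiagonal at a time.  As $\sum_{i<j}(j-i)=\binom{m+1}3$,
Lemma~\ref{lem:loewy}(a) gives both lower bounds.

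Let $Q_i$ consist of the matrices congruent to $1$ modulo $p^{i+1}$.  Then
$[Q_i,Q_0]Q_i^{\,p}\le Q_{i+1}$.  For strictly upper triangular $a$ we have
$a^p=0$, so $(1+a)^p\equiv1\pmod p$.  Thus $P^p\le Q_0$, and
Lemma~\ref{lem:loewy}(b) yields
\[
  \LL(P^p)\le\LL(Q_0)\le1+\binom m2(p^{k-1}-1).
\]
The group $P$ has $m-1$ generators and class $m-1$.  Apply
Theorem~\ref{thm:transfer} with $q=p$.
\end{proof}

The asymptotic value of $\Do$ in Theorem~\ref{thm:UT} is an instance of a
general formula.  A finite $p$-group $P$ of class less than $p$ is regular,
and Hall's theory \cite[\S4]{Hall} gives the following facts.  There are
nontrivial independent elements, of orders $n_1,\ldots,n_t$, such that
\[
  |P^{p^i}|=\prod_j\max(1,n_j/p^i)\qquad(i\ge0).
\]
Moreover, $(P^{p^i})^p=P^{p^{i+1}}$ and $[P^{p^i},P^{p^j}]\le P^{p^{i+j}}$.
The $n_j$ are thus invariants of $P$, and we put
$\mathsf D^*(P)=1+\sum_j(n_j-1)$.  For abelian $P$ this is Olson's value.

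\begin{theorem}[Asymptotic Olson formula]\label{thm:regular}
Fix a prime $p$ and $r\ge1$.  For finite $r$-generator $p$-groups $P$ of
class less than $p$,
\[
  \mathsf D^*(P)\le\Do(P)\le(1+o(1))\,\mathsf D^*(P)
  \qquad\text{as }|P|\to\infty .
\]
\end{theorem}

\begin{proof}
The lower bound is Lemma~\ref{lem:loewy}(a).  Lemma~\ref{lem:loewy}(b), with
$Q_i=P^{p^{i+1}}$, gives $\LL(P^p)\le1+\sum_j(n_j/p-1)$.  Hence
$p\,\LL(P^p)\le\mathsf D^*(P)$ for $P\ne1$.  Now use
Theorem~\ref{thm:transfer} with $q=p$ and $c=p-1$, and note that
$\mathsf D^*(P)\ge\log_p|P|$ tends to infinity.
\end{proof}

It remains to include $p=2$ and to make the gap arbitrarily large for a fixed
prime.

\begin{theorem}\label{thm:main}
For every prime $p$,
\[
  \boxed{\ \sup_P\frac{\LL(P)}{\Do(P)}=\infty,\ }
\]
where $P$ ranges over the finite metabelian $p$-groups.
\end{theorem}

\begin{proof}
Fix $h\ge1$, let $n=p^k$, and consider the commutative ring
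\[
  A=(\Z/n\Z)[t_1,\ldots,t_h]/(t_1^2,\ldots,t_h^2).
\]
Since $(1+t_j)^a=1+at_j$, the units $1+t_1,\ldots,1+t_h$ generate a group
$W\cong C_n^h$.  Let $P=A\rtimes W$, with multiplication
\[
  (a,v)(a',v')=(a+va',vv').
\]
This is a metabelian $p$-group.  The commutator of $(a,1)$ and $(0,1+t_j)$ is
$(\pm t_ja,1)$.  Hence $P$ is generated by the $h+1$ elements $(1,1)$ and
$(0,1+t_j)$, and a squarefree monomial of degree $i$ lies in
$\gamma_{i+1}(P)$.  For $i\ge1$, the subgroup $\gamma_{i+1}(P)$ is contained
in the $i$th power of the ideal $(t_1,\ldots,t_h)$, so $P$ has class $h+1$.

The $2^h$ squarefree monomials are independent elements of order $n$, and
their average degree is $h/2$.  By Lemma~\ref{lem:loewy}(a),
\begin{equation}\label{eq:lower}
  \LL(P)\ge2^h\Big(1+\frac h2\Big)(n-1).
\end{equation}

To bound $\Do(P)$, put $Q_i=p^iA\rtimes W^{p^{i+1}}$.  Clearly
$P^p\le Q_0$.  Let $(a,v)\in Q_i$ and $(a',v')\in Q_0$.  Then
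$v-1\in p^{i+1}A$ and $v'-1\in pA$.  The products of these two elements in the
two orders differ only in the first coordinate, by
\[
  (v-1)a'-(v'-1)a\in p^{i+1}A .
\]
So their commutator lies in the normal subgroup $p^{i+1}A$.  Also,
\[
  (a,v)^p=\bigl((1+v+\cdots+v^{p-1})a,\,v^p\bigr)\in Q_{i+1},
\]
because $1+v+\cdots+v^{p-1}\in pA$.  Lemma~\ref{lem:loewy}(b) therefore
applies to $Q_0$ and gives
\[
  \LL(P^p)\le\LL(Q_0)\le1+2^h(n-1)+h(n/p-1).
\]
The bounds on the class and the number of generators of $P$ do not depend on
$k$.  By Theorem~\ref{thm:transfer} with $q=p$,
\[
  \limsup_{k\to\infty}\frac{\Do(P)}n\le p2^h+h\le(p+1)2^h .
\]
Together with \eqref{eq:lower}, this shows that
\[
  \liminf_{k\to\infty}\frac{\LL(P)}{\Do(P)}\ge\frac{h+2}{2(p+1)} .
\]
Since $h$ is arbitrary, the theorem follows.
\end{proof}

\section{Concluding remarks}

Jennings' formula charges a commutator of weight $w$ at least $w$ times.  For
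large groups of class less than $p$ with a bounded number of generators,
Theorem~\ref{thm:regular} shows that the ordered Davenport constant
asymptotically charges it only once.

The constant in Theorem~\ref{thm:transfer} comes from a compactness argument,
and we obtain no explicit bound for it.  In particular, the proof does not
give the least $k$ for which $\UT_3(\Z/p^k\Z)$ violates the conjecture.  By
\cite{GJM1} it is at least $2$, and we do not know whether $k=2$ suffices for
every odd $p$.

\paragraph{Disclosure.}
This note was written by an AI system.  None of the proofs relies on machine
computation.

\end{document}
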